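# Boundedness of complements without the Fano type hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Shokurov's conjecture on the boundedness of complements in every dimension: a pair with DCC coefficients that has an $\mathbb R$-complement has an $n$-complement with $n$ bounded. We also prove the version with arbitrary coefficients and a klt $\mathbb R$-complement. The proof quotes two recent preprints, on good minimal models and on the index of semi-log canonical Calabi–Yau pairs. The cases of lc Fano fourfolds and four-dimensional lc singularities with hyperstandard coefficients do not use these preprints.

## 1. Introduction

We work over $\mathbb C$ with quasi-projective varieties. Let $X\to Z$ be a contraction of normal varieties, $z\in Z$ a point, and $B$ a boundary on $X$. The following conditions are required over some neighbourhood of $z$.

- An *$\mathbb R$-complement* of $(X/Z\ni z,B)$ is a boundary $B^+\ge B$ with $(X,B^+)$ lc and $K_X+B^+\sim_{\mathbb R}0$.
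- An *$n$-complement* is a boundary $B^+$ with $(X,B^+)$ lc, $n(K_X+B^+)\sim0$, and $nB^+\ge n\lfloor B\rfloor+\lfloor (n+1)\{B\}\rfloor$.

An $n$-complement is *monotonic* if $B^+\ge B$. In that case the rounding inequality is automatic, and $n$ may be replaced by any multiple.

### Results

**Theorem A.** *Let $d,p$ be positive integers and $\Lambda\subset[0,1]$ a DCC set. There is a positive multiple $n=n(d,p,\Lambda)$ of $p$ with the following property. If $\dim X=d$, the coefficients of $B$ lie in $\Lambda$, and $(X/Z\ni z,B)$ has an $\mathbb R$-complement, then it has an $n$-complement. If $\overline\Lambda\subset\mathbb Q$, the complement can be chosen monotonic.*

This is Shokurov's conjecture [Sho] in the form stated in [CHL, Conjecture 1.3].

**Theorem B.** *For positive integers $d,p$ there is a finite set $\mathcal N$ of positive multiples of $p$ with the following property. If $\dim X=d$ and $(X/Z\ni z,B)$ has a klt $\mathbb R$-complement, then it has an $n$-complement for some $n\in\mathcal N$. The coefficients of $B$ are arbitrary.*

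The klt hypothesis cannot be dropped when $d\ge3$ [Sho, Example 11].

We deduce both theorems from the following two statements.

- **Ind($k$).** For each finite set of rational numbers there is an integer $I>0$ such that $I(K_T+\Delta)$ is Cartier and linearly trivial for every connected projective slc pair $(T,\Delta)$ of dimension at most $k$ with coefficients in that set and $K_T+\Delta\sim_{\mathbb Q}0$.
- **GMM($d$).** Every projective lc pair of dimension at most $d$, with real boundary and pseudo-effective log canonical divisor, has a good log minimal model.

Ind(3) is [JL, Corollary 1.6]. Ind($k$) for $k\ge4$ is [OA2, Theorem 1.1], and GMM($d$) for all $d$ is [OA1, Introduction and Theorem 11.1]. The last two are 2026 preprints, which we quote and do not reprove. What we prove is that Ind($d$) and GMM($d$) imply Theorems A and B in dimension $d$.

The main step does not use GMM. For a positive integer $q$ put
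$$\Phi_q=\{1-r/l : r\in\tfrac1q\mathbb Z\cap[0,1],\ l\in\mathbb Z_{>0}\}.$$
Every hyperstandard set is contained in some $\Phi_q$. We write $B\in\Phi_q$ if all coefficients of $B$ lie in $\Phi_q$.

**Theorem C.** *Assume* Ind($d-1$). *There is $n=n(d,q)$ with the following property. Let $(X,B)$ be lc of dimension at most $d$, with $B\in\Phi_q$ and $-(K_X+B)$ semiample over $Z$. Exclude the case where $Z$ is a point and $K_X+B\sim_{\mathbb Q}0$. Then $(X/Z\ni z,B)$ has a monotonic $n$-complement for every $z$. Under* Ind($d$) *no exclusion is needed.*

Theorem C covers lc Fano pairs, as conjectured by Y. Xu [Xu, Conjecture 1.1]. It also covers all lc singularities, by taking $X=Z$. For $d=4$ it needs only Ind(3).

By [CHL, Theorem 1.4], Theorem A and good minimal models (in the relative form 2.8 below) imply the effective log Iitaka fibration conjecture for real DCC coefficients. Finite sets of rational coefficients are treated in [OA3].

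**Corollary D.** *For every $d$ and every DCC set $\Lambda\subset[0,1]$ there is $m$ such that $|\lfloor m(K_X+B)\rfloor|$ defines the Iitaka fibration, up to birational equivalence, of every projective lc pair of dimension $d$ with $B\in\Lambda$ and $\kappa(K_X+B)\ge0$.*

### Previous results

For $X$ of Fano type over $Z$, Theorem A is due to Birkar [Bir19] for hyperstandard coefficients. Filipazzi–Moraga [FM] and Han–Liu–Shokurov [HLS] extended it to DCC coefficients. Theorem B in the Fano type case is due to Shokurov [Sho]. The bounded klt complements of [OA4] also concern Fano type varieties.

Without the Fano type hypothesis, the best results I know are the following.

- Theorem A was known for $d\le3$, by Filipazzi–Moraga–Xu [FMX] together with [HLS]. The lc Fano case in these dimensions is in [Xu].
- Theorem B was known for $d\le3$, by Chen–Han–Xue [CHX].
- In all dimensions, Hashizume [Has, Theorem 5.4] treated projective dlt pairs with hyperstandard coefficients and $-(K_X+B)$ nef and log big.
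- Assuming good minimal models, [CHL, Theorem 1.6] treats varieties with $-K_X$ nef and a klt $\mathbb R$-complement. The bound also depends on a non-vanishing order and a Betti number.

### Method

The starting point is the idea of [Has, Lemma 2.16 and Theorem 5.4]. A vanishing theorem for lc pairs allows a complement to be lifted from a single lc centre, with the rest of the reduced boundary left in place. No complements have to be glued. Gluing is a main difficulty in [FMX].

Hashizume needs $-(K_X+B)$ to be big on every lc centre of a dlt pair, which fails in our setting. We therefore apply his idea on the ample model $Y$ of $-(K_X+B)$, using the Ambro–Fujino vanishing theorem. We lift from the image $W$ in $Y$ of one minimal lc centre $V$. The variety $W$ is of Fano type over its image in $Z$, even when $X$ and $Y$ are not.

This requires subadjunction to $W$ with bounded denominators (Proposition 5.1). A canonical bundle formula for $V\to W$ is not enough, because we have no control of the ramification in its Stein factorization. We instead realize each divisor over $W$ as the image of an lc centre of a new ambient pair, and bound the index there.

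## 2. Conventions and quoted results

We follow [KM] and [Kol]. Log discrepancies are written $a(E,X,B)$. An lc centre is always a proper subvariety. A *stratum* of a reduced snc divisor is an irreducible component of an intersection of one or more of its components.

For $\mathbb Q$-divisors, $D\sim D'$ means that $D-D'$ is principal, and $H^0(Y,D)=\{\psi:\operatorname{div}\psi+D\ge0\}\cup\{0\}$.

We may always assume that $z$ is closed, by replacing it with a general closed point of its closure. We take $Z$ affine and shrink it around $z$ freely.

Let $V\to W$ be a projective surjection of normal varieties and $E$ a prime divisor over $V$. The restriction of $\operatorname{ord}_E$ to $\mathbb C(W)$ is either trivial or equal to $m\operatorname{ord}_P$, for a prime divisor $P$ over $W$ and an integer $m=m(E/P)>0$. We say that $E$ is *horizontal*, or *lies over* $P$, respectively.

Generalized pairs $(W,B_W,\mathbf M)$ over $Z$ are as in [BZ]. Their complements are defined using $K_W+B_W^++\mathbf M_W$. If such a pair is generalized klt and $-(K_W+B_W+\mathbf M_W)$ is nef and big over $Z$, then $W$ is of Fano type over $Z$ (cf. [Bir19, 2.13]).

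**2.1. Dlt pairs** [Kol, §§4.1–4.2]. Let $(X,B)$ be dlt. It has a log resolution that is an isomorphism over its snc locus. Each lc centre $V$ is normal, and iterated residues give a dlt pair with $K_V+\Delta=(K_X+B)|_V$. This pair is klt exactly when $V$ is minimal. If $\dim X\le d$ and $B\in\Phi_q$, then $\Delta\in\Phi_{q'}$ for some $q'=q'(d,q)$ [Bir19, Lemma 3.3].

If $X$ is also $\mathbb Q$-factorial, every reduced divisor $T\le\lfloor B\rfloor$ is Cohen–Macaulay [KM, 5.25], and adjunction makes it an slc pair.

For $(X,B)$ lc and a log resolution $g:X'\to X$, put $\Gamma=g_*^{-1}B+\operatorname{Exc}(g)$. A $(K_{X'}+\Gamma)$-MMP over $X$ gives a $\mathbb Q$-factorial dlt model $(X_1,B_1)$. By [KM, 3.38], $X_1\dashrightarrow X'$ is an isomorphism at the generic point of every lc centre of $(X_1,B_1)$.

**2.2. Vanishing** (Ambro, Fujino; [Fuj11, Theorem 6.3]). Let $X'\xrightarrow{h}Y\to Z$ be projective morphisms, with $X'$ smooth and $Z$ affine. Let $\Delta$ be a boundary with snc support. Let $N\sim_{\mathbb Q}K_{X'}+\Delta+h^*A$ be Cartier, with $A$ ample over $Z$. Then $H^1(Y,h_*\mathcal O(N))=0$. Moreover, the support of every nonzero local section of $R^1h_*\mathcal O(N)$ contains the image of $X'$ or of a stratum of $\lfloor\Delta\rfloor$.

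**2.3. Linking** [Kol, Theorem 4.40]. Let $(X,B)$ be dlt and $f:X\to Y$ a contraction with $K_X+B\sim_{\mathbb Q,Y}0$. Let $V$ be a minimal lc centre and $R$ an lc centre with $f(V)\cap f(R)\ne\emptyset$. Then $R$ contains an lc centre that is $\mathbb P^1$-linked to $V$. In particular $f(V)\subset f(R)$.

**2.4. Lc closures** [HX, Theorem 1.1]. Let $(X,\Delta)$ be $\mathbb Q$-factorial dlt with rational boundary, and projective over a normal variety $Y$. Suppose it has a good minimal model over a dense open set $U\subset Y$, and every lc centre meets the preimage of $U$. Then it has a good minimal model over $Y$. An MMP with scaling of an ample divisor reaches one [Bir12, Theorem 4.1].

**2.5. The moduli part** [Amb, Theorem 0.2]. Let $(V,\Delta)$ be klt with rational boundary. Let $V\to W'$ be a contraction of varieties projective over $Z$, with $K_V+\Delta\sim_{\mathbb Q,W'}0$. Then the moduli b-divisor descends to a birational model of $W'$, where it is nef over $Z$.

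**2.6. Complements on Fano type varieties.** Fix $d,p,q$. Let $(W,B_W,\mathbf M)$ be generalized lc of dimension at most $d$, with $p\mathbf M$ b-Cartier. Let $W\to Z$ be a Fano type contraction and $z\in Z$.

(a) If $B_W\in\Phi_q$ and $-(K_W+B_W+\mathbf M_W)$ is nef over $Z$, there is a monotonic $n$-complement over $z$, with $n=n(d,p,q)$. See [Bir19, Theorem 1.10] and [FM, Theorem 1.2].

(b) If the pair is generalized klt and $K_W+B_W+\mathbf M_W\sim_{\mathbb R}0$, there is an $n$-complement over $z$, with $n$ in a finite set of multiples of $p$ depending only on $d,p$. This is [Sho, Theorem 16] for generalized pairs; see [CHHX]. We use it only for Theorem B.

**2.7. ACC and polytopes.** Fix the dimension.

(a) Lc thresholds with coefficients in DCC sets satisfy the ACC [HMX, Theorem 1.1].

(b) The coefficients of projective lc pairs with $K+\Delta\equiv0$ and coefficients in a given DCC set lie in a finite subset [HMX, Theorem 1.5].

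(c) Every $b\in\mathbb R_{\ge0}^k$ has a neighbourhood $\mathcal U$, in the smallest rational affine subspace containing it, with the following property. If the $D_j$ are effective Weil divisors and $(X,\sum b_jD_j)$ is lc, then $(X,\sum x_jD_j)$ is lc for all $x\in\mathcal U$ [HLS, Theorem 5.6].

**2.8. The relative MMP.** Assume GMM($d$). Let $(X,\Delta)$ be $\mathbb Q$-factorial dlt of dimension at most $d$ and projective over $Z$. Then an MMP over $Z$ with scaling of an ample divisor ends with a Mori fibre space or a good minimal model.

We recall the reduction. By [BCHM] we may assume that $K_X+\Delta$ is pseudo-effective over $Z$. Take a log resolution, with the reduced exceptional divisor added to the boundary. Compactify it to a log smooth pair over a projective closure $\overline Z$. Add the pullback of a general member of $|(2d+1)H|$, with $H$ very ample on $\overline Z$.

By the bound on lengths of extremal rays, every MMP for this pair is over $\overline Z$, so it cannot end with a Mori fibre space. By GMM($d$) and [Bir12, Theorem 4.1], an MMP with scaling ends with a good minimal model. Its restriction over $Z$ is a good log minimal model of $(X,\Delta)$. Apply [Bir12, Theorem 4.1] again.

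## 3. Lifting sections

The rounding in the next proof is that of [Has, §5.1], and goes back to [PS] and [Bir19].

**Lemma 3.1.** *Let $(X,B)$ be lc with $B\in\Phi_q$. Let $X\xrightarrow fY\to Z$ be contractions with $Z$ affine and $-(K_X+B)\sim_{\mathbb Q}f^*A$, where $A$ is ample over $Z$. Let $g:X'\to X$ be a log resolution, and put*
$$h=fg,\qquad K_{X'}+B'=g^*(K_X+B),\qquad S=B'^{=1}.$$
*Let $C\subsetneq Y$ be closed, and let $T$ be the sum of the components of $S$ mapped into $C$. Assume:*

$(*)$ *every stratum of $S$ mapped into $C$ is contained in $T$.*

*Put $\mathcal L_n=\mathcal O_{X'}(\lfloor-n(K_{X'}+B')\rfloor)$. Then*
$$H^0(X',\mathcal L_n)\to H^0(T,\mathcal L_n|_T)$$
*is surjective for every $n\ge0$ divisible by $q$.*

*Proof.* Put $L=-(K_{X'}+B')$, $B''=B'-S$ and $N=\lceil nL-B''\rceil$. The coefficients of $B''$ are less than $1$. Hence $E=N-\lfloor nL\rfloor$ is effective, and it is supported in $\operatorname{Supp}B''$.

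We check that $E$ is $g$-exceptional. A non-exceptional component of $B''$ has coefficient $b=1-r/l<1$, with $r\le1$ and $nr\in\mathbb Z$. Then $nb\in\frac1l\mathbb Z$, so
$$nb\le\lceil nb\rceil\le nb+1-\tfrac1l\le(n+1)b<nb+1.$$
Its coefficient in $E$ is therefore $\lceil nb\rceil-\lfloor(n+1)b\rfloor=0$. Since $L$ is a pullback from $X$, it follows that $H^0(X',\mathcal L_n)=H^0(X',N)$.

The divisor $\Theta=N-nL+B''$ has coefficients in $[0,1)$ and support in $\operatorname{Supp}B''$. We have
$$N-T=K_{X'}+(S-T)+\Theta+(n+1)L.$$
No stratum of $S-T$ is contained in $T$, so by $(*)$ none maps into $C$. By 2.2, the connecting map $h_*\mathcal O_T(N)\to R^1h_*\mathcal O(N-T)$ is zero, and $H^1(Y,h_*\mathcal O(N-T))=0$. Thus $H^0(X',N)\to H^0(T,N|_T)$ is surjective.

Finally, $\mathcal L_n|_T\to\mathcal O_T(N)$ is injective, because $E$ and $T$ have no common component. The lemma follows. ∎

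Condition $(*)$ holds if $h^{-1}(C)$ is a divisor having simple normal crossings with $S$. Indeed, a stratum of $S$ mapped into $C$ lies in a component of $h^{-1}(C)$, and the snc condition forces that component to belong to $S$. Such resolutions always exist.

**Corollary 3.2.** *Let $(X,B)\to Y\to Z$ be as in Lemma 3.1, with $B$ any rational boundary. If $R_1,R_2$ are lc centres meeting the fibre $X_z$, then $f(R_1)\cap f(R_2)\ne\emptyset$.*

*Proof.* Suppose not. Apply the lemma with $n=0$, with $q$ a common denominator of the coefficients of $B$, and with $C=f(R_1)\sqcup f(R_2)$. Then $T=T_1\sqcup T_2$, where $T_i$ maps onto $f(R_i)$. The function equal to $i$ on $T_i$ extends to $X'$, so it comes from $Z$. It would take both values $1$ and $2$ at $z$. ∎

## 4. The index over an lc centre

Passing from a global slc index to a local index follows [Fuj01] and [FMX].

**Proposition 4.1.** *Assume* Ind($d-1$). *There is an even multiple $I=I(d,q)$ of $q$ with the following property. Let $(X,B)$ be lc of dimension at most $d$, with $B\in\Phi_q$. Let $f:X\to Y$ be a contraction with $\dim Y>0$ and $K_X+B\sim_{\mathbb Q,Y}0$. Let $C$ be $Y$ or the image of an lc centre. Then $I(K_X+B)\sim0$ over a neighbourhood of the generic point of $C$.*

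*Proof.* **Step 1: reduction to a closed point.** Let $k=\dim C$, and let $H_1,\dots,H_k$ be general hyperplane sections of $Y$. By Bertini's theorem on a log resolution, $(X,B+\sum f^*H_i)$ is lc with coefficients in $\Phi_q$. It has an lc centre mapping to a point $y\in C\cap H_1\cap\dots\cap H_k$.

The $H_i$ are Cartier, and every neighbourhood of $y$ contains the generic point of $C$. So we may assume $C=\{y\}$. We may also assume that $Y$ is affine and $K_X+B\sim_{\mathbb Q}0$.

**Step 2: a dlt model.** Construct a dlt model as in 2.1, from a log resolution on which the preimage of $y$ is a divisor having simple normal crossings with $\Gamma$. An lc centre of this model over $y$ comes from a stratum of $\lfloor\Gamma\rfloor$ over $y$. That stratum lies in a component of $\lfloor\Gamma\rfloor$ over $y$. This component is not contracted, since the MMP is an isomorphism at the generic point of the stratum.

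We may therefore assume that $(X,B)$ is $\mathbb Q$-factorial dlt, and that the sum $T=\sum T_i$ of the components of $\lfloor B\rfloor$ over $y$ contains every lc centre over $y$. In particular $T\neq0$.

**Step 3: a trivialization on $T$.** Adjunction gives a projective slc pair $(T,B_T)$ with $K_T+B_T\sim_{\mathbb Q}0$. By 2.1 and 2.7(b), applied to its components, its coefficients lie in a finite set depending only on $d,q$. Apply Ind($d-1$) to each connected component. We obtain an even multiple $I=I(d,q)$ of $q$ and a generator of $\mathcal O_T(I(K_T+B_T))$.

Write $K_{T_i}+\Delta_i=(K_X+B)|_{T_i}$. The generator gives rational $I$-canonical forms $\theta_i$ on $T_i$ with $\operatorname{div}\theta_i=-I\Delta_i$. Their residues agree at the generic points of $T_i\cap T_j$.

**Step 4: lifting.** Take a log resolution $X'\to X$ that is an isomorphism over the snc locus. In the notation of Lemma 3.1, the strata of $S$ are the strict transforms of the lc centres. So $(*)$ holds for the strict transform $T'=\sum T_i'$ of $T$.

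By adjunction and crepancy, $\theta_i^{-1}$ generates $\mathcal L_I|_{T_i'}$. These sections agree at the generic points of $T_i'\cap T_j'$. Since $T'$ is snc, they glue to a generator of $\mathcal L_I|_{T'}$. Lift it by Lemma 3.1, with $Z=Y$.

We obtain an effective $\mathbb Q$-Cartier divisor $R\sim-I(K_X+B)$ that does not contain $T$. It is numerically trivial on the connected fibre $f^{-1}(y)$ and does not contain that fibre. Hence it is disjoint from the fibre, and $I(K_X+B)\sim0$ over a neighbourhood of $y$. ∎

## 5. Subadjunction with bounded denominators

Subadjunction through a minimal dlt centre is studied in [Kol, §4.5] and [FH]. For the base of a fibration, bounds on denominators appear in [Bir19, Proposition 6.3] and [OA3]. We need such bounds for the image of a minimal lc centre.

**Proposition 5.1.** *Assume* Ind($d-1$), *and let $I=I(d,q)$. There is $q''=q''(d,q)$ with the following property.*

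*Let $(X,B)$ be $\mathbb Q$-factorial dlt of dimension at most $d$, with $B\in\Phi_q$. Let $X\xrightarrow fY\to Z$ be contractions with $\dim Y>0$ and $K_X+B\sim_{\mathbb Q,Y}0$. Let $V$ be a minimal lc centre, or $V=X$ if the pair is klt, and write $K_V+\Delta=(K_X+B)|_V$. Let $W$ be the normalization of $C=f(V)$, and $\phi:V\to W$ the induced map. Then:*

1. *There is a $\mathbb Q$-Cartier divisor $D$ on $Y$ with $C\not\subset\operatorname{Supp}D$ and $I(K_X+B)\sim If^*D$.*
2. *There is a generalized klt pair $(W,B_W,\mathbf M)$ over $Z$ with $K_W+B_W+\mathbf M_W=D|_W$, with $B_W\in\Phi_{q''}$, and with $I\mathbf M$ b-Cartier.*
3. *The generalized log discrepancy of a prime divisor $P$ over $W$ is*
$$\alpha(P)=\min\left\{\frac{a(E,V,\Delta)}{m(E/P)}: E\text{ lies over }P\right\}.$$

*Proof.* **Step 1: forms.** By Proposition 4.1 there is a rational $I$-canonical form $\Omega$ on $X$ with $\operatorname{div}\Omega+IB=0$ over a neighbourhood of the generic point of $C$.

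A multiple of this vertical divisor differs from a pullback by the divisor of a rational function. That function has no horizontal zeros or poles, so it belongs to $\mathbb C(Y)$. Hence
$$\operatorname{div}\Omega+IB=If^*D$$
for a $\mathbb Q$-Cartier divisor $D$ that is zero near the generic point of $C$. This proves (1). If $W$ is a point there is nothing more to prove.

Put $D_W=D|_W$, and let $\omega$ be the iterated residue of $\Omega$ along $V$. Then $\operatorname{div}\omega+I\Delta=I\phi^*D_W$. For a prime divisor $E$ over $V$ put
$$\ell(E)=1+\tfrac1I\operatorname{ord}_E\omega\in\tfrac1I\mathbb Z.$$
Then
$$a(E,V,\Delta)=\ell(E)-\operatorname{ord}_E(\phi^*D_W).\tag{5.1}$$
Let $V\to W'\to W$ be the Stein factorization.

**Claim.** *For each prime divisor $P$ over $W$ there is an integer $k_P$ such that*
$$\ell(E)\ge m(E/P)\,k_P/I$$
*for every $E$ lying over $P$. For each prime divisor $P'$ over $W'$ lying over $P$, equality holds for some $E$ lying over $P'$.*

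We prove the claim in Steps 2 and 3.

**Step 2: a new ambient pair.** Choose a smooth projective birational model $\widehat W\to W$ on which $P$ is a divisor. The map $\widehat W\to C$ is the blow-up of a nonzero ideal of $\mathcal O_C$. Let $\widehat Y$ be the normalized blow-up of $Y$ along the preimage of this ideal in $\mathcal O_Y$. The strict transform of $C$ in $\widehat Y$ is finite and birational over $\widehat W$, so it equals $\widehat W$.

Choose an effective Cartier divisor $H$ on $\widehat Y$ that contains $P$ and the preimage of the blown-up locus, but does not contain $\widehat W$. We identify $U=\widehat Y\setminus H$ with an open subset of $Y$. It contains the generic point of $C$.

Take a log resolution $g:X'\to X$ such that:

- the map $h:X'\to\widehat Y$ is a morphism;
- $g_*^{-1}B+\operatorname{Exc}(g)+h^*H$ has snc support;
- $g$ is an isomorphism over the snc locus of $(X,B)|_{f^{-1}U}$.

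Let $\Gamma$ have coefficient $1$ along $\operatorname{Exc}(g)$ and $h^{-1}(H)$, and agree with $B$ elsewhere. Then $\Gamma\in\Phi_q$.

For small rational $\varepsilon>0$, the pair $(X',\Gamma-\varepsilon h^*H)$ is dlt, and all its lc centres meet $h^{-1}(U)$. Over $U$, the pair $(X,B)$ is a good minimal model of it. So 2.4 applies.

Since $h^*H$ is a pullback from $\widehat Y$, the resulting MMP over $\widehat Y$ is also a $(K_{X'}+\Gamma)$-MMP. It ends with a dlt pair $(X'',\Gamma'')$ such that $K_{X''}+\Gamma''$ is semiample over $\widehat Y$. Let $f'':X''\to Y''$ be the associated contraction. Over $U$, the map $Y''\to\widehat Y$ is an isomorphism and $(X'',\Gamma'')$ is crepant birational to $(X,B)$.

Over $U$, the divisor $K_{X'}+\Gamma$ is relatively $\mathbb Q$-linearly equivalent to an effective $g$-exceptional divisor. The MMP contracts curves over $U$ only inside the transforms of this divisor. So it is an isomorphism at the generic point of $V$.

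Let $V''$ be the transform of $V$, and write $K_{V''}+\Delta''=(K_{X''}+\Gamma'')|_{V''}$. The map $f''(V'')\to\widehat W$ is proper and birational. Let $P''\subset f''(V'')$ be the strict transform of $P$.

**Step 3: proof of the claim.** Let $\widehat W'$ be the normalization of $\widehat W$ in $\mathbb C(W')$. Every $P'$ lying over $P$ is a divisor on $\widehat W'$. Since $V''\to\widehat W'$ is surjective, some prime divisor $E_{P'}\subset V''$ dominates $P'$.

The preimage of $H$ in $X''$ is a union of components of $\lfloor\Gamma''\rfloor$. It contains $E_{P'}$ but not $V''$. Hence $E_{P'}$ is an lc centre of $(X'',\Gamma'')$ and has coefficient $1$ in $\Delta''$. Its image in $Y''$ is $P''$.

Proposition 4.1 now applies to $P''\subset Y''$, with the same $I$. It gives a rational $I$-canonical form $\Omega''$ with $\operatorname{div}\Omega''+I\Gamma''=0$ over a neighbourhood of the generic point of $P''$.

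Both $\Omega$ and $\Omega''$ trivialize $I(K_{X''}+\Gamma'')$ over a neighbourhood of the generic point of $C$. So $\Omega=u\Omega''$, where $u\in\mathbb C(Y)$ is a unit at that point. Taking residues gives $\omega=(u|_C)\,\omega''$, where $\operatorname{div}\omega''+I\Delta''=0$ over the generic point of $P''$.

If $E$ lies over $P$, its centre on $V''$ maps onto $P''$. Therefore
$$\ell(E)=a(E,V'',\Delta'')+\tfrac1I\,m(E/P)\operatorname{ord}_P(u|_C).$$
The first term is nonnegative, and it vanishes for $E=E_{P'}$. The claim holds with $k_P=\operatorname{ord}_P(u|_C)$.

**Step 4: the nef part.** By the claim and (5.1), the minimum in (3) exists and equals
$$\alpha(P)=k_P/I-\operatorname{ord}_P(D_W).\tag{5.2}$$
It is positive because $(V,\Delta)$ is klt. On every normal projective birational model $\sigma:\widehat W\to W$, define
$$B_{\widehat W}=\sum_P(1-\alpha(P))P,\qquad \mathbf M_{\widehat W}=\sigma^*D_W-K_{\widehat W}-B_{\widehat W}.$$
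By (5.2), the coefficients of $I\mathbf M_{\widehat W}$ are integers.

Make the same definitions for $V\to W'$, using the pullback of $D_W$ and compatible canonical divisors. The resulting number $\alpha'(P')$ is the lc threshold over the generic point of $P'$. So we obtain the usual discriminant and moduli b-divisors of $(V,\Delta)\to W'$. Call the latter $\mathbf M'$.

Suppose $P'$ lies over $P$ with ramification index $e$. The equality statement in the claim gives $\alpha'(P')=e\,\alpha(P)$. In particular the sum defining $B_{\widehat W}$ is finite. Let $\rho:\widehat W'\to\widehat W$ be the normalization in $\mathbb C(W')$. The Hurwitz formula gives
$$K_{\widehat W'}+B_{\widehat W'}=\rho^*(K_{\widehat W}+B_{\widehat W}),\qquad\text{hence}\qquad \mathbf M'_{\widehat W'}=\rho^*\mathbf M_{\widehat W}.\tag{5.3}$$

By 2.5, $\mathbf M'$ descends to a model $W_0'$ on which it is nef over $Z$. By flattening $W_0'\to W$, choose $\widehat W$ smooth such that $\widehat W'$ dominates $W_0'$. Apply (5.3) to $\widehat W$ and to all higher models. It shows that $\mathbf M$ descends to $\widehat W$ and is nef over $Z$ there. Since $\widehat W$ is smooth, $I\mathbf M_{\widehat W}$ is Cartier.

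**Step 5: the coefficients.** We argue as in [Bir19, Proposition 6.3]. Let $P$ be a prime divisor on $W$. Choose a prime divisor $E$ on $V$ dominating it, and put $m=m(E/P)$.

By 2.1, $a(E,V,\Delta)=r/l$ with $r\in\frac1{q'}\mathbb Z\cap(0,1]$ and $l\in\mathbb Z_{>0}$. By (5.1) and (5.2),
$$c:=r/l-m\,\alpha(P)=\ell(E)-mk_P/I\in\tfrac1I\mathbb Z_{\ge0}.$$
If $c=0$, then $\alpha(P)=r/(lm)$. If $c>0$, then $1/l\ge r/l>c\ge1/I$, so $l<I$. In that case $m\,\alpha(P)\in\frac1{q'I!}\mathbb Z\cap(0,1]$. In both cases $1-\alpha(P)\in\Phi_{q''}$, with $q''=q'\cdot I!$. ∎

We record a consequence of (3). Let $G$ be an $\mathbb R$-Cartier divisor on $W$, and let $E$ lie over $P$ with $m=m(E/P)$. Then
$$a(E,V,\Delta+\phi^*G)=c_E+m\,(\alpha(P)-\operatorname{ord}_PG),\tag{5.4}$$
where $c_E=a(E,V,\Delta)-m\,\alpha(P)\ge0$ does not depend on $G$. For each $P$, we have $c_E=0$ for some $E$. Adding $\phi^*G$ does not change the log discrepancy of a horizontal divisor.

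## 6. Proof of Theorem C

Monotonic complements push forward from a dlt model. So we may assume that $(X,B)$ is $\mathbb Q$-factorial dlt. Let $f:X\to Y$ be the contraction over $Z$ defined by $-(K_X+B)$.

If $\dim Y=0$, we are in the excluded case. There 2.7(b) and Ind($d$) show that $B$ is its own complement, of bounded index. From now on assume $\dim Y>0$.

Shrink $Z$ so that every lc centre meets $X_z$. Take $V$, $C$, $W$, $D$ and $(W,B_W,\mathbf M)$ as in Proposition 5.1. The divisor $-D$ is ample over $Z$. By 2.3, every lc centre mapped into $C$ is mapped onto $C$.

**Step 1: extension.** We show that restriction
$$H^0(Y,-nD)\longrightarrow H^0(W,-nD_W)\tag{6.1}$$
is surjective for every $n\ge0$ divisible by $I$. The map is defined because $C\not\subset\operatorname{Supp}D$. If $C=Y$ there is nothing to prove.

Otherwise, take a resolution as in Lemma 3.1 such that $h^{-1}(C)$ is a divisor and $h^{-1}(C)\cup\operatorname{Supp}B'\cup\operatorname{Supp}h^*D$ is snc. Then $T\ne0$, and every stratum of $T$ dominates $C$. In particular no stratum of $T$ lies in $\operatorname{Supp}h^*D$. By Proposition 5.1(1),
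$$\mathcal L_n\cong\mathcal O_{X'}(\lfloor-nh^*D\rfloor).$$

Let $\psi\in H^0(W,-nD_W)$. Each component $T_i$ of $T$ maps onto $W$. Rounding commutes with restriction to $T_i$, by the snc condition. So the pullback of $\psi$ is a section of $\mathcal L_n|_{T_i}$.

These sections agree on $T_i\cap T_j$, because each component of this intersection dominates $C$. They therefore glue on $T$. By Lemma 3.1 the result lifts to
$$H^0(X',-nh^*D)=H^0(Y,-nD),$$
and the lift restricts to $\psi$. This proves that (6.1) is surjective.

**Step 2: construction of the complement.** The case $n=0$ of (6.1) shows that $W$ maps to its image $Z_W\subset Z$ by a contraction. Note that $z\in Z_W$. Since $-D_W$ is ample over $Z_W$, the variety $W$ is of Fano type over $Z_W$.

Apply 2.6(a). There is a multiple $n=n(d,q)$ of $I$ and, after shrinking $Z$, a nonzero $\psi\in H^0(W,-nD_W)$ such that $(W,B_W+G_W,\mathbf M)$ is generalized lc, where
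$$G_W=\tfrac1n\operatorname{div}\psi-D_W\ge0.$$
If $W$ is a point, take $\psi=1$.

Lift $\psi$ to $\widetilde\psi$ by (6.1), and put
$$G=\tfrac1n\operatorname{div}\widetilde\psi-D\ge0,\qquad B^+=B+f^*G.$$
Then $n(K_X+B^+)\sim0$, $C\not\subset\operatorname{Supp}G$ and $G|_W=G_W$. By (5.4), the pair $(V,\Delta+\phi^*G_W)$ is lc.

**Step 3: $(X,B^+)$ is lc near $X_z$.** If $V=X$, this has just been shown. Suppose that $V\neq X$ and the assertion fails.

Let $t\in[0,1)$ be the lc threshold of $f^*G$ with respect to $(X,B)$ near $X_z$, and put $B_t=B+tf^*G$. The number $t$ is rational. After shrinking $Z$, the pair $(X,B_t)$ is lc. It has an lc centre $R\subset f^{-1}(\operatorname{Supp}G)$ that meets $X_z$. The subvariety $V$ is also an lc centre of it.

Since $-(K_X+B_t)\sim_{\mathbb Q}-(1-t)f^*D$, Corollary 3.2 gives $f(R)\cap C\ne\emptyset$.

The pair $(X,B_t)$ is snc at the generic point of $V$. Take a dlt model of it that is an isomorphism over this point. Adjunction to the strict transform $V_t$ gives the crepant pullback of $(V,\Delta+t\phi^*G_W)$. This pair is klt, because $(V,\Delta)$ is klt, $(V,\Delta+\phi^*G_W)$ is lc, and $t<1$. So $V_t$ is a minimal lc centre.

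The centre $R$ is the image of an lc centre of the dlt model. By 2.3,
$$C\subset f(R)\subset\operatorname{Supp}G,$$
a contradiction. Hence $B^+$ is a monotonic $n$-complement. ∎

## 7. Proof of Theorem A

We combine the anticanonical MMP used in [FMX] with the perturbation method of [FM] and [HLS]. We may assume $0,1\in\Lambda$.

**Step 1: perturbing the coefficients.** The set $\overline\Lambda$ satisfies the DCC. By 2.7(a), there is $\delta\in(0,1)$ such that no threshold $\operatorname{lct}(X,0;\Delta)$ with $\dim X\le d+1$ and $\Delta\in\overline\Lambda$ lies in $[1-\delta,1)$.

The positive elements of $\Lambda$ are bounded away from $0$. Cover them by finitely many short closed intervals, and take the largest element of $\overline\Lambda$ in each. Together with $0$, this gives $b=(b_1,\dots,b_k)\in\overline\Lambda^{\,k}$ and a map $j:\Lambda\to\{1,\dots,k\}$ such that
$$(1-\delta)\,b_{j(\gamma)}\le\gamma\le b_{j(\gamma)}\qquad\text{for all }\gamma\in\Lambda.$$
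For $B\in\Lambda$ and $x\in[0,1]^k$, let $B(x)$ be obtained from $B$ by replacing each coefficient $\gamma$ with $x_{j(\gamma)}$.

Let $\mathcal U$ be a neighbourhood of $b$ as in 2.7(c), valid in all dimensions at most $d+1$. Write
$$b=\sum_{i=1}^s\lambda_ix^i,\qquad\lambda_i>0,\quad\sum\lambda_i=1,\quad x^i\in\mathcal U\cap[0,1]^k\cap\mathbb Q^k.$$
If $b$ is rational, take $s=1$. Passing from $B$ to $B(x^i)$ preserves the coefficients $0$ and $1$. These choices depend only on $d$ and $\Lambda$, and they have the following property.

> **(P)** Let $(X,B)$ be lc, with $\dim X\le d+1$ and $B\in\Lambda$. Suppose $K_X$ is $\mathbb Q$-Cartier and, for each $\gamma>0$, so is the sum of the components of $B$ with coefficient $\gamma$. Then each $(X,B(x^i))$ is lc.

Indeed, $(1-\delta)B(b)\le B$, so $(X,B(b))$ is lc by the choice of $\delta$. Then 2.7(c) applies.

Let $q$ be a common denominator of the coordinates of all the $x^i$. Let $n_0$ be $p$ times the integer $n(d,q)$ of Theorem C.

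**Step 2: complements of the perturbed pairs.** Let $(X/Z\ni z,B)$ be as in Theorem A, and let $x$ be one of the $x^i$. We show that $B(x)$ has a monotonic $n_0$-complement.

Let $\Theta$ be an $\mathbb R$-complement of $B$. Shrink $Z$ so that $(X,\Theta)$ is lc and $K_X+\Theta\sim_{\mathbb R}0$. Let $(X_1,\Theta_1)$ be a $\mathbb Q$-factorial dlt model. Let $B_1\le\Theta_1$ have coefficient $1$ along $\lfloor\Theta_1\rfloor$ and agree with $B$ elsewhere. The pushforward of $B_1(x)$ is at least $B(x)$, so it suffices to treat $(X_1,B_1(x))$.

The divisor $G=\Theta_1-B_1(x)$ need not be effective, but it is supported in $\operatorname{Supp}\{\Theta_1\}$. So $(X_1,\Theta_1+\varepsilon G)$ is a dlt pair for small $\varepsilon>0$, and
$$K_{X_1}+\Theta_1+\varepsilon G\sim_{\mathbb R}-\varepsilon\,(K_{X_1}+B_1(x)).$$
Run the MMP of 2.8 for this pair, and let $X_2$ be its last model. The map is crepant for $K_{X_1}+\Theta_1$, so $(X_2,\Theta_2)$ is lc. Since $X_2$ is $\mathbb Q$-factorial, $(X_2,B_2)$ is lc. By (P), so is $(X_2,B_2(x))$.

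Suppose the MMP ends with a Mori fibre space, and let $F$ be its general fibre. Fix an ample Cartier divisor $H$ on $F$ restricted from $X_2$. By the contraction theorem, every $\mathbb Q$-divisor on $X_2$ restricts on $F$ to a rational multiple of $H$, up to $\mathbb Q$-linear equivalence. Put $B_F=B_2|_F$.

Consider the cone $\operatorname{Spec}\bigoplus_{m\ge0}H^0(F,mH)$, of dimension at most $d+1$. If $K_F+\Delta\sim_{\mathbb R}-rH$, then the cone over $(F,\Delta)$ is lc if and only if $(F,\Delta)$ is lc and $r\ge0$ [Kol, §3.1].

We have $-(K_F+B_F)\sim_{\mathbb R}(\Theta_2-B_2)|_F\ge0$, so the cone over $(F,B_F)$ is lc. The $\mathbb Q$-Cartier hypotheses of (P) hold on the cone, because all the divisors involved are proportional to $H$. So the cone over $(F,B_F(x))$ is lc, and $-(K_F+B_F(x))$ is nef. But $K_F+B_F(x)$ is ample on a fibre of this Mori fibre space, a contradiction.

Thus $-(K_{X_2}+B_2(x))$ is semiample over $Z$. Theorem C gives a monotonic $n_0$-complement $B_2^+$ of $B_2(x)$. On a common resolution with maps $\mu_1,\mu_2$ to $X_1,X_2$, the negativity lemma gives
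$$\mu_1^*(K_{X_1}+B_1(x))\le\mu_2^*(K_{X_2}+B_2(x))\le\mu_2^*(K_{X_2}+B_2^+).$$
So the crepant transform of $B_2^+$ on $X_1$ is a monotonic $n_0$-complement of $B_1(x)$.

**Step 3: averaging.** Let $B^{+,i}\ge B(x^i)$ be the complements on $X$ given by Step 2. If $\overline\Lambda\subset\mathbb Q$, then $s=1$ and $B^{+,1}\ge B(b)\ge B$, and we are done.

In general, choose $\eta>0$ with $n_0s\eta<1-b_j$ for all $j$ such that $b_j<1$. In particular $s\eta<1$. By Dirichlet's theorem there are integers $m\ge1$ and $m_i$ with $|m\lambda_i-m_i|<\eta$. Then $m_i\ge0$ and $\sum m_i=m$. Put
$$n=mn_0,\qquad B^+=\sum_i\frac{m_i}{m}B^{+,i}.$$
The integer $n$ depends only on $d,p,\Lambda$. The pair $(X,B^+)$ is lc, and $n(K_X+B^+)\sim0$.

Let a prime divisor have coefficient $\gamma$ in $B$ and $\beta$ in $B^+$, and put $j=j(\gamma)$. If $b_j=1$, then $\beta=1$. Otherwise
$$n\beta\ge n_0\sum_im_ix^i_j\ge nb_j-n_0s\eta>(n+1)b_j-1\ge(n+1)\gamma-1.$$
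Since $n\beta$ is an integer, $n\beta\ge\lfloor(n+1)\gamma\rfloor$. So $B^+$ is an $n$-complement. ∎

## 8. Proof of Theorem B

We lift a complement from the base of a fibration, as in [Sho] and [CHX].

An $n$-complement of a larger boundary is an $n$-complement of a smaller one. So we may assume that $(X,B)$ is klt and $K_X+B\sim_{\mathbb R}0$. After a small modification, $X$ is $\mathbb Q$-factorial.

For small $\varepsilon>0$, run the MMP of 2.8 for
$$K_X+(1+\varepsilon)B\sim_{\mathbb R}\varepsilon B\sim_{\mathbb R}-\varepsilon K_X.$$
Since $B\ge0$, it ends with a model $X_2$ on which $-K_{X_2}$ is semiample over $Z$. Let $f:X_2\to Y$ be the associated contraction. The pair $(X_2,B_2)$ is klt and crepant to $(X,B)$. Since this is a $(-K_X)$-MMP,
$$a(E,X_2,0)\le1\quad\text{for every prime divisor }E\text{ on }X.\tag{8.1}$$

If $\dim Y=0$, then $B_2=0$, and Ind($d$) bounds the index of $K_{X_2}$. This is also the index of $K_X+B$, so $B$ is its own complement, of bounded index.

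Assume $\dim Y>0$. Apply Proposition 5.1 to $(X_2,0)$, with $V=X_2$ and $W=Y$. We obtain $D$, $(Y,B_Y,\mathbf M)$ and $\alpha$, with $-D$ ample over $Z$.

The divisor $B_2\sim_{\mathbb R}-f^*D$ is effective, hence vertical. So $B_2=f^*G$ with $0\le G\sim_{\mathbb R}-D$. By (5.4), $(Y,B_Y+G,\mathbf M)$ is generalized klt. Its log discrepancies are $\alpha_G(P)=\alpha(P)-\operatorname{ord}_PG$.

Consider the exceptional prime divisors $P$ over $Y$ over which some prime divisor of $X$ lies. There are finitely many, and (8.1) gives $\alpha(P)\le1$ for each. Let $\sigma:Y'\to Y$ extract exactly these divisors [BZ, Lemma 4.6]. Then $B_{Y'}\ge0$ and $-\sigma^*D$ is nef and big over $Z$. So $Y'$ is of Fano type over $Z$.

Apply 2.6(b) to $(Y',B_{Y'}+\sigma^*G,\mathbf M)$, with $pI$ in place of $p$. We get an $n$-complement, where $n$ lies in a finite set of multiples of $pI$ depending only on $d,p$. Its boundary has the form $B_{Y'}+\sigma^*G^+$, with $G^+=\frac1n\operatorname{div}\psi-D$ for some $\psi\in\mathbb C(Y)$.

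Put $\alpha^+(P)=\alpha(P)-\operatorname{ord}_PG^+$. The definition of a complement gives $\alpha^+(P)\ge0$ for every $P$ over $Y$, and
$$n\,\alpha^+(P)<(n+1)\,\alpha_G(P)\quad\text{for every prime divisor }P\text{ on }Y'.\tag{8.2}$$

By (5.4), the sub-pair $(X_2,f^*G^+)$ has nonnegative log discrepancies. Also $n(K_{X_2}+f^*G^+)\sim0$. Let $(X,B^+)$ be its crepant transform. We claim that every prime divisor $E$ on $X$ satisfies
$$n\,a(E,X,B^+)<(n+1)\,a(E,X,B).\tag{8.3}$$

If $E$ is horizontal, the two log discrepancies are equal and positive. Otherwise $E$ lies over a prime divisor $P$ on $Y'$. By (5.4), the two log discrepancies are then $c_E+m\,\alpha^+(P)$ and $c_E+m\,\alpha_G(P)$, with $c_E\ge0$. So (8.3) follows from (8.2).

Since $nB^+$ is integral, (8.3) says that $nB^+\ge\lfloor(n+1)B\rfloor\ge0$. Thus $B^+$ is an $n$-complement. ∎
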